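\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\OO}{\mathrm O}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\D}{\mathcal D}
\newcommand{\A}{\mathcal A}
\newcommand{\KK}{\mathcal K}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title{Finiteness of arithmetic groups with reflective covers}
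\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A reflective cover of a rational arithmetic group $\Gamma\subset\OO^+(n,2)$ is a finite cover of the affine cone over its modular orbifold that is ramified, but only along mirrors of reflections in $\Gamma$. Radicals of reflective modular forms give cyclic examples. We prove that, up to conjugation, only finitely many $\Gamma$ with $n\geq12$ have a reflective cover. This is a non-abelian form of the finiteness conjecture of Gritsenko and Nikulin. For all other $\Gamma$ in these dimensions, every local system on the mirror complement extends across the mirrors, and no modular form is reflective, even modulo a prime. The main tool is a pair of Hilbert modular surfaces in a Siegel threefold whose fundamental groups are glued along a thin, congruence dense subgroup of $\SL_2(\Z)$.
\end{abstract}

\maketitle

\section{Introduction}

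Let $V$ be a rational quadratic space of signature $(n,2)$ with $n\geq3$. Choose a connected component $\D^\bullet=\D_V^\bullet$ of
\[
 \{Z\in V\otimes\C:\ (Z,Z)=0,\ (Z,\overline Z)<0\}.
\]
It is the affine cone over the type IV domain $\D=\D^\bullet/\C^\times$. Write $\OO^+$ for the isometries preserving this component. A \emph{rational arithmetic group} is a finite-index subgroup $\Gamma$ of $\OO^+(L)$ for some lattice $L\subset V$. A vector $x\in V$ of positive norm $(x,x)$ defines a reflection and a mirror,
\[
 \sigma_x(v)=v-\frac{2(v,x)}{(x,x)}x,\qquad \D_x^\bullet=\{Z\in\D^\bullet:\ (Z,x)=0\}.
\]
We call $x$ a \emph{root} of $\Gamma$ if $\sigma_x$ or $-\sigma_x$ belongs to $\Gamma$. The mirrors of $\Gamma$ are the mirrors of its roots.

A non-constant modular form for $\Gamma$ is \emph{reflective} if its divisor is supported on these mirrors. Such forms arose in the work of Borcherds \cite{Bor95} and Gritsenko--Nikulin \cite{GN98} as denominators of generalized Kac--Moody algebras, and Gritsenko and Nikulin conjectured that they occur in only finitely many situations. Ma \cite{Ma17,Ma18} proved finiteness theorems for the underlying lattices. Recently Li and Wang \cite{LW26} treated all finite-index subgroups as well. They showed that, for $n\geq 3$, reflective forms whose multiplicities are at most a given $N$ are finite in number up to scalars and conjugation.

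A reflective form is a unit on the mirror complement
\[
 \Omega_\Gamma=\D^\bullet\setminus\bigcup_{x\text{ root of }\Gamma}\D_x^\bullet,
\]
so it reflects only the abelian part of the topology of this space. Consider the orbifold fundamental groups
\[
 B_\Gamma=\pi_1^{\mathrm{orb}}(\Gamma\backslash\Omega_\Gamma),\qquad
 \widetilde\Gamma=\pi_1^{\mathrm{orb}}(\Gamma\backslash\D^\bullet).
\]
The first is the braid group of $\Gamma$, and the second is a central extension of $\Gamma$ by $\Z$. The kernel of the surjection $B_\Gamma\to\widetilde\Gamma$ is generated by the \emph{meridians}, the small loops in $\D^\bullet$ around the mirrors. We define a \emph{reflective cover} of $\Gamma$ to be a finite unramified cover of the orbifold $\Gamma\backslash\Omega_\Gamma$ on which some meridian has nontrivial monodromy.

The $\ell$-th roots of a reflective form define a reflective cover for all large $\ell$, whatever its multiplicities are. Thus Borcherds' form $\Phi_{12}$ gives examples with $n=26$. There are also non-abelian examples. Mirror complements are the moduli spaces of smooth lattice-polarized K3 surfaces. In degree two, where $n=19$, the surface is a double plane, and level structures on the branch sextic give reflective covers with monodromy in $\mathrm{Sp}_{20}(\Z/\ell)$. More generally, any local system with nontrivial monodromy around a mirror gives rise to a reflective cover. The conjecture of Gritsenko and Nikulin therefore has the following non-abelian form.

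\begin{problem}\label{problem}
Do only finitely many rational arithmetic groups have a reflective cover?
\end{problem}

The closest earlier result goes back to Toledo \cite{Tol93}. Building on Deligne's central extensions \cite{Del78}, he showed that a fixed power of the meridian of a smooth totally geodesic divisor in a compact type IV quotient dies in every finite quotient of the fundamental group of the complement. Hu and Wu \cite{HW26} recently applied this idea to mirrors, to construct projective surfaces with infinite fundamental group and no nontrivial finite \'etale cover. The argument takes place in a tubular neighborhood of the divisor. It requires disjoint mirrors, and it cannot exclude double covers, because half-integral weights provide a square root of the normal bundle. In rank one, ball quotients do have many covers branched along totally geodesic divisors \cite{ST22}. For octonionic hyperbolic manifolds, covers with small branch locus are studied in \cite{FL24}.

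We answer Problem~\ref{problem} for $n\geq12$.

\begin{theorem}\label{main}
Up to conjugation, only finitely many rational arithmetic groups $\Gamma\subset\OO^+(n,2)$ with $n\geq12$ have a reflective cover. There are none with $n\geq200$.
\end{theorem}

Here the dimension, the lattice and the finite-index subgroup all vary, and no condition is imposed on the degree, the monodromy group or the ramification indices of the cover. Our method does not reach $3\leq n\leq11$, and we leave Problem~\ref{problem} open in that range.

For the groups outside the finite list, the theorem reduces the finite quotients and the linear representations of the braid group to those of the arithmetic group. Put $\overline B_\Gamma=\pi_1^{\mathrm{orb}}(\Gamma\backslash(\Omega_\Gamma/\C^\times))$.

\begin{corollary}\label{cor:groups}
For all but finitely many conjugacy classes of $\Gamma$ with $n\geq12$, the following hold.
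\begin{enumerate}
\item The maps $B_\Gamma\to\widetilde\Gamma$ and $\overline B_\Gamma\to\Gamma$ induce isomorphisms of profinite completions.
\item Every finite-dimensional representation of $B_\Gamma$ or $\overline B_\Gamma$, over any field, factors through $\widetilde\Gamma$ or $\Gamma$, respectively.
\item If $\Gamma$ has a root, then $B_\Gamma$ and $\overline B_\Gamma$ are neither residually finite nor linear.
\end{enumerate}
\end{corollary}

By (2), a holonomic system of modular differential equations that is singular only along the mirrors has no monodromy around them. The case of cyclic covers already gives a statement about modular forms.

\begin{corollary}\label{cor:forms}
For all but finitely many conjugacy classes of $\Gamma$ with $n\geq12$, the following holds. Let $\ell\geq2$, and let $F\neq0$ be a meromorphic modular form of integral weight for a finite-index subgroup of $\Gamma$. If $\ell$ divides the order of $F$ along every prime divisor of $\D$ other than the mirrors of $\Gamma$, then it also divides the orders along the mirrors. In particular, $\Gamma$ has no reflective modular form.
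\end{corollary}

For $n\geq12$, the last assertion removes the bound $N$ from the finiteness of modular groups in \cite{LW26}.

The proof has three steps. The first concerns one explicit arrangement of Humbert surfaces in a Siegel threefold (Theorem~\ref{thm:model}). Two Hilbert modular surfaces avoid this arrangement, and each of them determines a lift $\iota_\pm$ of $\Gamma(8)\subset\SL_2(\Z)$ to the fundamental group of the complement. We show that
\begin{equation}\label{eq:outline}
 \iota_+=\iota_-\ \text{ on a congruence dense subgroup},\qquad
 \iota_+(X)\iota_-(X)^{-1}\ \text{ is a meridian}
\end{equation}
for a suitable $X\in\Gamma(8)$. By Serre's congruence subgroup theorem \cite{Ser70}, the two lifts agree on a congruence subgroup in any finite quotient. Hence they agree everywhere, and the meridian dies. The underlying principle, that a double along a non-separable subgroup is not residually finite, is familiar from Long and Niblo \cite{LN91}.

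The second step places this threefold across a given mirror of $\Gamma$ so that it meets no mirrors beyond those of the model (Proposition~\ref{prop:criterion}). We prescribe the embedding at each prime and average over the orthogonal complement by Siegel's formula, as in the Conway--Thompson theorem \cite[Chapter II]{MH73}. For a lattice whose discriminant group has square-free exponent with odd part $D$, the expected number of obstructions is at most
\begin{equation}\label{eq:outline2}
 C_n\,16^{\omega(D)}D^{-1/2},\qquad C_n\longrightarrow0\quad(n\to\infty),
\end{equation}
where $\omega$ counts prime divisors (Theorem~\ref{thm:lattices}). This leaves finitely many lattices.

The third step treats the finite-index subgroups of one $\OO^+(L)$. This division of the problem follows \cite{LW26}, where the last step is handled by fixed-point ratios. We need an algebraic statement instead: the roots of a subgroup of large index lie in a few proper submodules modulo a large prime power (Proposition~\ref{prop:confined}). The second step then applies again.

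\section{Removable mirrors and a Siegel threefold}\label{sec:model}

In this section, we set up the formal properties of meridians and prove \eqref{eq:outline}.

An \emph{arrangement} in $V$ is a set $\A$ of positive lines that is invariant under some rational arithmetic group and is spanned by vectors of bounded norm in some lattice. Its mirrors form a locally finite family. Let $\Omega_\A\subset\D^\bullet$ be their complement, with base point $o$. For a rational arithmetic group $\Gamma$ preserving $\A$, let $B(\Gamma,\A)$ be the orbifold fundamental group of $\Gamma\backslash\Omega_\A$. Its elements are pairs consisting of $\gamma\in\Gamma$ and a homotopy class of paths in $\Omega_\A$ from $o$ to $\gamma o$, and there is an exact sequence
\[
 1\longrightarrow\pi_1(\Omega_\A)\longrightarrow B(\Gamma,\A)\longrightarrow\Gamma\longrightarrow1.
\]
The meridians of one mirror are conjugate in $\pi_1(\Omega_\A)$ up to inversion. We say that a line of $\A$, or a vector spanning it, is \emph{removable in $\A$} if its meridians lie in every finite-index subgroup of $B(\Gamma,\A)$. This does not depend on $\Gamma$, since any two choices are commensurable. By complex conjugation, it does not depend on the component $\D^\bullet$ either. A group $\Gamma$ has no reflective cover exactly when every root is removable in the arrangement of all its roots.

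\begin{lemma}\label{lem:formal}
Let $\A'\subset\A$ be arrangements in $V$.
\begin{enumerate}
\item A line of $\A'$ that is removable in $\A$ is removable in $\A'$.
\item If all lines of $\A\setminus\A'$ are removable in $\A$, then a line that is removable in $\A'$ is removable in $\A$.
\item Let $V'\subset V$ have signature $(3,2)$, and let $\A|_{V'}$ consist of the lines of $\A$ contained in $V'$. Suppose that no other line of $\A$ has a mirror meeting $\D_{V'}^\bullet$. Then a line that is removable in $\A|_{V'}$ is removable in $\A$.
\end{enumerate}
\end{lemma}

\begin{proof}
A homomorphism carries the intersection of all finite-index subgroups into the corresponding intersection in the target. Applying this to $B(\Gamma,\A)\to B(\Gamma,\A')$ gives (1). This map is surjective, with kernel generated by the meridians of $\A\setminus\A'$. Under the hypothesis of (2), every homomorphism from $B(\Gamma,\A)$ to a finite group therefore factors through it.

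For (3), let $\Gamma'$ be the subgroup of $\Gamma$ fixing $V'^\perp$ pointwise. It is arithmetic in $\OO^+(V')$. The inclusion $\Omega_{\A|_{V'}}\subset\Omega_\A$ induces a homomorphism $B(\Gamma',\A|_{V'})\to B(\Gamma,\A)$, which takes a meridian of any line to a meridian of the same line.
\end{proof}

We now define the model. Let $P=\mathfrak{sl}_2(\Q)$ with the form $(a,b)=\tr(ab)$, of signature $(2,1)$. Write $E_{ij}$ for the matrix units and $h=E_{11}-E_{22}$. Put
\[
 S=P\perp\Q u\perp\Q t,\qquad (u,u)=\tfrac12,\qquad (t,t)=-1,
\]
\[
 r_0=\tfrac12h+u,\qquad S_0=\mathfrak{sl}_2(\Z)\oplus\Z r_0\oplus\Z t.
\]
The lattice $S_0$ is the orthogonal sum of the hyperbolic plane $\Z E_{12}+\Z E_{21}$ and the lines spanned by $r_0$, $h-r_0$, $t$, which have norms $1,1,-1$. Hence
\begin{equation}\label{eq:S0}
 S_0=\Z r_0\perp W_0,\qquad W_0\simeq\langle1\rangle\perp\langle1\rangle\perp\langle-1\rangle\perp\langle-1\rangle.
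\end{equation}
Let $\A_0$ be the arrangement spanned by the vectors
\[
 x\in r_0+8S_0,\qquad (x,x)=1.
\]
It is preserved by the principal congruence subgroup $\Gamma_0\subset\OO^+(S_0)$ of level $8$. The group $\SL_2=\Spin(P)$ acts on $P$ by conjugation and fixes $u$ and $t$. Its congruence subgroup $\Gamma(8)$ maps into $\Gamma_0$, because $gr_0-r_0=gE_{11}g^{-1}-E_{11}$.

For $|\lambda|\leq4$, the vector $w_\lambda=3t+\lambda u$ has negative norm, and $(w_{\pm4},w_{\pm4})=-1$. Set
\[
 T_\pm=P\perp\Q w_{\pm4}.
\]
These spaces have signature $(2,2)$. Let $\tau\mapsto\xi(\tau)$ be an $\SL_2(\R)$-equivariant identification of the upper half-plane $\mathbb H$ with one sheet of the vectors of norm $-1$ in $P\otimes\R$. For the appropriate component $\D_S^\bullet$, we obtain an equivariant map
\[
 Z:\mathbb H\times[-4,4]\longrightarrow\D_S^\bullet,\qquad
 Z(\tau,\lambda)=\xi(\tau)+i\,\frac{w_\lambda}{|(w_\lambda,w_\lambda)|^{1/2}},
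\]
with $Z(\tau,\pm4)\in\D_{T_\pm}^\bullet$.

Let $\varepsilon\in M_2(\Z)$ be an idempotent with $\varepsilon\equiv E_{11}\pmod 8$. Its image and kernel are two cusps of $\mathbb H$, and we call the geodesic joining them a \emph{wall}. Every wall is an edge of the Farey tessellation, with endpoints congruent to $\infty$ and $0$ in $\mathbb P^1(\Z/8)$. The walls ending at $\infty$ are the lines $\operatorname{Re}\tau\in8\Z$.

\begin{lemma}\label{lem:walls}
No mirror of $\A_0$ meets $\D_{T_+}^\bullet$ or $\D_{T_-}^\bullet$. The point $Z(\tau,\lambda)$ lies on a mirror of $\A_0$ if and only if $\lambda=0$ and $\tau$ lies on a wall. The mirror corresponding to the wall of $\varepsilon$ is that of $\varepsilon-\frac12+u$.
\end{lemma}

\begin{proof}
Write a norm one vector $x\in r_0+8S_0$ as
\[
 x=x_P+au+bt,\qquad x_P\in\tfrac a2h+8\,\mathfrak{sl}_2(\Z),\qquad a\equiv1,\quad b\equiv0\pmod8.
\]
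The orthogonal complement of $T_\pm$ is spanned by $s_\pm=3u\pm2t$, which has norm $\frac12$. We have $2(x,s_\pm)=3a\mp4b\equiv3\pmod8$. The projection of $x$ to $T_\pm$ therefore has norm $1-2(x,s_\pm)^2<0$, so it is not orthogonal to any negative plane in $T_\pm\otimes\R$. This proves the first assertion.

Next, $x$ is orthogonal to $Z(\tau,\lambda)$ if and only if $x_P\perp\xi(\tau)$ and $a\lambda=6b$. These conditions give $(x_P,x_P)\geq0$ and $|b|\leq\frac23|a|$, whence
\[
 1\geq\frac{a^2}2-b^2\geq\frac{a^2}{18}.
\]
The congruences force $a=1$ and then $b=\lambda=0$. Now $(x,x)=1$ means that $\det x_P=-\frac14$, that is, that $\varepsilon=x_P+\frac12$ is an idempotent. It is congruent to $E_{11}$ modulo $8$, and every such idempotent arises in this way. Finally, $x_P\perp\xi(\tau)$ holds exactly on the geodesic joining the eigenlines of $x_P$.
\end{proof}

Consider the Farey triangle with vertices $1,\frac32,2$. None of its vertices is congruent to $0$ or $\infty$ modulo $8$, so none is an endpoint of a wall. Put $X=1+8E_{12}$, and let $X_1,X_2,X_3$ be the $\SL_2(\Z)$-conjugates of $X$ that fix the three vertices.

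\begin{lemma}\label{lem:dense}
No proper congruence subgroup of $\Gamma(8)$ contains $X_1,X_2,X_3$.
\end{lemma}

\begin{proof}
After conjugating in $\SL_2(\Z)$, the triangle has vertices $\infty,0,1$, and $X_i=1+8n_i$ with
\[
 n_1=E_{12},\qquad n_2=-E_{21},\qquad n_3=E_{12}-E_{21}-h.
\]
These matrices form a basis of $\mathfrak{sl}_2(\Z)$. The closure of $\langle X_1,X_2,X_3\rangle$ in $\prod_p\SL_2(\Z_p)$ contains the subgroups $1+8\Z_pn_i$ of each factor. For odd $p$ they generate $\SL_2(\Z_p)$. For $p=2$ and $\nu\geq3$, the elements $1+2^\nu n_i$ generate $\Gamma(2^\nu)/\Gamma(2^{\nu+1})\simeq\mathfrak{sl}_2(\F_2)$. So the closure equals that of $\Gamma(8)$.
\end{proof}

\begin{theorem}\label{thm:model}
The vector $r_0$ is removable in $\A_0$.
\end{theorem}

\begin{proof}
Choose $\tau_0$ inside the triangle with vertices $1,\frac32,2$, and take $o=Z(\tau_0,4)$ as the base point for $B=B(\Gamma_0,\A_0)$. We join $o$ to $Z(\tau_0,-4)$ by the path $\lambda\mapsto Z(\tau_0,\lambda)$, which avoids the mirrors. Since $\mathbb H$ is simply connected, the equivariant maps $Z(\cdot,\pm4):\mathbb H\to\Omega_{\A_0}$ define homomorphisms
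\[
 \iota_\pm:\Gamma(8)\longrightarrow B.
\]
If $c$ is a path in $\mathbb H$ from $\tau_0$ to $g\tau_0$, then $\iota_+(g)\iota_-(g)^{-1}$ is the boundary loop of the rectangle $Z(c\times[-4,4])$.

For $g=X_i$, let $c$ go into the corresponding cusp within the triangle, follow a horocycle deep in that cusp, and return within the translated triangle. All Farey edges crossed by $c$ end at this cusp, so none is a wall. By Lemma~\ref{lem:walls}, the rectangle avoids the mirrors, and
\begin{equation}\label{eq:agree}
 \iota_+(X_i)=\iota_-(X_i),\qquad i=1,2,3.
\end{equation}
For $g=X$, let $c$ go vertically from $\tau_0$ to height $2$, horizontally for a distance $8$, and down to $\tau_0+8$. It crosses exactly one wall, namely $\operatorname{Re}\tau=8$. The rectangle thus meets the mirrors in one point, which lies on the mirror of $x=Xr_0$. The intersection is transverse: the real part of $(Z,x)$ depends only on $\tau$, the imaginary part depends only on $\lambda$, and each has a simple zero. Hence
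\begin{equation}\label{eq:meridian}
 \iota_+(X)\iota_-(X)^{-1}\ \text{ is a meridian of }Xr_0.
\end{equation}

Let $f:B\to G$ be a homomorphism to a finite group. We claim that $f\iota_+$ and $f\iota_-$ agree on a congruence subgroup of $\Gamma(8)$. The space $T_+$ is isotropic of discriminant $2$, so $\Spin(T_+)$ is the restriction of scalars of $\SL_2$ from $\Q(\sqrt2)$. By Serre \cite{Ser70}, all its arithmetic subgroups are congruence subgroups. The reflection $\sigma_u$ takes $T_+$ to $T_-$, commutes with $\Spin(P)$, and sends $Z(\tau,4)$ to $Z(\tau,-4)$.

Choose an arithmetic subgroup $\Lambda\subset\Spin(T_+)(\Q)$ whose image in $\OO(S)$ lies in $\Gamma_0\cap\sigma_u\Gamma_0\sigma_u$. Let $\widetilde\Lambda$ be the orbifold fundamental group of $\Lambda\backslash\D_{T_+}^\bullet$. It is an extension of $\Lambda$ by the cyclic group generated by the loop $\zeta:\theta\mapsto e^{2\pi i\theta}o$. By Lemma~\ref{lem:walls}, both the inclusion and $\sigma_u$ map $\D_{T_+}^\bullet$ into $\Omega_{\A_0}$. Composing the induced homomorphisms with $f$, we get
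\[
 f_+,f_-:\widetilde\Lambda\longrightarrow G.
\]
Since $\C^\times$ acts on $\Omega_{\A_0}$, we have $f_+(\zeta)=f_-(\zeta)$. Call this element $z$.

The elements mapped into $\langle z\rangle$ by both $f_+$ and $f_-$ form a finite-index subgroup of $\widetilde\Lambda$. On this subgroup $f_+f_-^{-1}$ is a homomorphism to $\langle z\rangle$ that kills $\zeta$. Its kernel is therefore the full inverse image of a finite-index subgroup $\Lambda_1\subset\Lambda$, which is a congruence subgroup. For $g\in\Gamma(8)\cap\Lambda_1$, the elements $f\iota_\pm(g)$ are the images under $f_\pm$ of the same element $(g,Z(c,4))$ of this kernel. This proves the claim.

The subgroup on which $f\iota_+=f\iota_-$ is thus a congruence subgroup. By \eqref{eq:agree} and Lemma~\ref{lem:dense}, it is all of $\Gamma(8)$. By \eqref{eq:meridian}, $f$ kills the meridians of $Xr_0$, and these are conjugate in $B$ to those of $r_0$.
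\end{proof}

\section{Effective bounds for maximal groups}\label{sec:bounds}

In this section, we transplant Theorem~\ref{thm:model} to higher dimensions and prove \eqref{eq:outline2}. From now on,
\[
 k=n+2\geq14,\qquad d=k-5\geq9.
\]
A subscript $p$ on a space or a lattice denotes its completion. We use the following facts from \cite{OM63}. For odd $p$, a unimodular $\Z_p$-lattice is determined by its rank $m$ and its determinant, and it splits off $\lfloor(m-1)/2\rfloor$ hyperbolic planes. For any $p$, a maximal even $\Z_p$-lattice is the sum of hyperbolic planes and an anisotropic lattice of rank at most four. On a $p$-adic space of dimension at least three, the determinant and the spinor norm of an isometry can be prescribed arbitrarily.

Call a lattice $L$ \emph{reduced} if it is integral and primitive and $L^\vee/L$ has square-free exponent. The following reduction is classical and goes back to Watson.

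\begin{lemma}\label{lem:reduced}
After rescaling the form, every rational arithmetic group preserves a reduced lattice.
\end{lemma}

\begin{proof}
Take a maximal invariant integral lattice $L$, and let $e$ be the exponent of $L^\vee/L$. If $p^2\mid e$, then $L+(e/p)L^\vee$ is invariant, integral and larger than $L$. So $e$ is square-free. Now divide the form by its content.
\end{proof}

Fix a reduced lattice $L$, and let $D$ be the odd part of the exponent of $L^\vee/L$. Since $|\det L|\leq(2D)^k$, there are finitely many isometry classes with given $k$ and $D$. From now on, roots are taken primitive in $L$. For $\delta\mid D$, put
\[
 M_\delta=L\cap\delta L^\vee,\quad\text{equipped with the form }\delta^{-1}(\cdot,\cdot).
\]
For $p\mid D$, the lattice $L_p$ has two nonzero Jordan blocks, of scales $1$ and $p$. The same is true of $M_{\delta,p}$, and the two blocks are interchanged when $p\mid\delta$. Let $\rho_p(\delta)$ be the rank of the unimodular block of $M_{\delta,p}$.

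If $x$ is a root of $\OO^+(L)$ and $(x,L)=e\Z$ with $e>0$, then $e\mid2D$ and $(x,x)\in\{e,2e\}$. We call the odd part $\delta$ of $e$ the \emph{type} of $x$. Thus
\begin{equation}\label{eq:type}
 x\in M_\delta,\qquad (x,x)\in\{\delta,2\delta,4\delta\}.
\end{equation}

Fix a root $r$ of type $\delta$. A \emph{frame} at $p$ is a linear map $j:S_p\to V_p$ such that
\[
 j(r_0)=r,\qquad (jy,jy)=(r,r)(y,y)\quad\text{for all }y.
\]
We call it \emph{admissible} if the following holds for every primitive anisotropic $y\in S_{0,p}$ with $\sigma_{jy}\in\OO(L_p)$:
\begin{equation}\label{eq:admissible}
 (y,y)\in\Z_p^\times,\qquad\text{and, if $p=2$,}\quad y\in\Z_2r_0+8W_{0,2}.
\end{equation}
For odd $p$, a frame with $j(S_0)\subset M_{\delta,p}$ is admissible. Indeed, $j(S_{0,p})$ is then a unimodular summand of $M_{\delta,p}$. A primitive vector in it pairs onto $\Z_p$, so its reflection preserves $M_{\delta,p}$ only if its norm is a unit.

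For a $\Z_p$-lattice $M$, put $\vol(M)=|\det M|_p^{1/2}$. This is its volume for the self-dual measure. Let $\pr_j$ be the orthogonal projection from $V_p$ to $j(S_p)^\perp$. For a full lattice $M\subset V_p$,
\begin{equation}\label{eq:projection}
 \vol(\pr_jM)=\frac{\vol(M)}{\vol(M\cap j(S_p))}.
\end{equation}
Let $b_1,\dots,b_4$ be an orthogonal basis of $W_0$ with norms $\eta_i=\pm1$, as in \eqref{eq:S0}.

\begin{lemma}\label{lem:crude}
Let $p$ be any prime, and let $\varphi$ be a linear form on $V_p$ with $\varphi(r)=0$. There is an admissible frame $j$ with $\varphi\circ j=0$ and $\vol(\pr_jL_p)\leq p^{60}$. If $p\nmid2D$, one can arrange in addition that $j(S_0)\subset L_p$, so that $\pr_jL_p$ is unimodular.
\end{lemma}

\begin{proof}
Put $c=(r,r)$ and $N=L_p\cap r^\perp$. Since $c$ divides $p^2$ in $\Z_p$, we have $p^2L_p\subset\Z_pr\perp N$. The dual $N^\vee$ is the projection of $L_p^\vee\subset p^{-1}L_p$, so $N^\vee\subset p^{-3}N$. Let $N'$ be a maximal even lattice in $r^\perp$ containing $pN$. Then
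\[
 N'\subset(pN)^\vee\subset p^{-4}L_p.
\]
If $p\nmid2D$, we take $N'=N$.

As $\rk N'\geq13$, it contains five mutually orthogonal hyperbolic pairs $e_i,f_i$, with $(e_i,f_i)=1$. After relabeling, $\varphi(e_5)$ divides the values of $\varphi$ on all ten vectors. For $i\leq4$, subtract from $e_i$ and $f_i$ suitable multiples of $e_5$. This does not change their inner products, and yields four orthogonal hyperbolic pairs in $N'\cap\ker\varphi$.

If $p\nmid2D$, the lattice $W_{0,p}$ with its form multiplied by $c$ is a sum of two hyperbolic planes. We map it onto two of these planes, which proves the last assertion. Otherwise, define
\[
 j(b_i)=p^{-7}e_i+\tfrac12\eta_ic\,p^7f_i,\qquad 1\leq i\leq4.
\]
This is a frame, and $p^{11}j(S_0)\subset L_p$. By \eqref{eq:projection}, $\vol(\pr_jL_p)\leq p^{55}|c|_p^{-5/2}\leq p^{60}$.

Let $y=ar_0+\sum y_ib_i$ be primitive in $S_{0,p}$, and suppose that the reflection in $x=jy$ preserves $L_p$. For $v=p^4f_i\in L_p$,
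\[
 2p^{-6}y_i^2=2(x,v)^2=(x,x)\,(v-\sigma_xv,v)\in\Z_p.
\]
Hence $y_i\in p^3\Z_p$ for all $i$. So $a$ is a unit, and \eqref{eq:admissible} holds.
\end{proof}

When $D$ varies, we need a more economical frame at its prime divisors. In the next lemma, the volume of $\pr_jM_{\delta',p}$ is computed with the form of $M_{\delta'}$.

\begin{lemma}\label{lem:fine}
For $p\mid D$ there is an admissible frame $j$ such that, for all $\delta'\mid D$,
\[
 \vol(\pr_jM_{\delta',p})\leq
 \begin{cases}
  p^{-1/2},&\text{if $p$ divides both or neither of $\delta,\delta'$},\\
  p^{(5-\rho_p(\delta))/2},&\text{otherwise}.
 \end{cases}
\]
\end{lemma}

\begin{proof}
We work with the form of $M=M_{\delta,p}$, in which $r$ has unit norm $c$. Put $\rho=\rho_p(\delta)$. Write $M=J_0\perp J_1$, where $J_0$ is unimodular of rank $\rho$ and contains $r$, and $J_1$ is $p$-modular. Up to a homothety and a unit multiple of the form, $M_{\delta',p}$ is $M$ in the first case. In the second case it is $M^\vee(p)$, the dual lattice with its form multiplied by $p$. These two lattices have volumes $p^{-(k-\rho)/2}$ and $p^{-\rho/2}$.

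If $\rho\geq6$, then $J_0\cap r^\perp$ contains two hyperbolic planes. So there is a frame with $j(S_0)\subset J_0$. It is admissible, and $\vol(\pr_jM)=p^{-(k-\rho)/2}\leq p^{-1/2}$.

If $\rho\leq5$, then $\rk J_1\geq9$. So $J_1$ contains four orthogonal pairs of isotropic vectors $e_i,f_i$ with $(e_i,f_i)=p$. Put
\[
 j(b_i)=p^{-1}e_i+\tfrac12\eta_icf_i.
\]
Then $M\cap j(S_p)=\Z_pr\perp p\,j(W_{0,p})$ has volume $p^{-4}$, and $\vol(\pr_jM)=p^{-(k-\rho-8)/2}\leq p^{-1/2}$. To check admissibility, let $y=ar_0+w$ be primitive, with $w\in W_{0,p}$. If $w\in pW_{0,p}$, its norm is a unit. Otherwise $x=p\,jy$ is primitive in $M$, with $(x,M)=p\Z_p$ and $(x,x)\in p^2\Z_p$, so it does not define a reflection of $M$.

For both frames, $M^\vee\cap j(S_p)=j(S_{0,p})$, which has volume $p^{-5/2}$ in $M^\vee(p)$. The second bound follows from \eqref{eq:projection}.
\end{proof}

We next bound the average number of short vectors in a spinor genus. Let $v_d$ be the volume of the unit ball in $\R^d$, and let $\mathbb A$ be the ring of adeles of $\Q$.

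\begin{lemma}\label{lem:mean}
Let $Y$ be a lattice in a positive definite rational space $K$ of dimension $d\geq9$. Let $\Sigma$ be a finite set of primes, containing $2$, outside which $Y$ is unimodular. For $b>0$, the mean over $g\in\Spin(K)(\Q)\backslash\Spin(K)(\mathbb A)$ of
\[
 \#\{z\in K:\ 0<(z,z)\leq b,\ z\in g_pY_p\text{ for all }p\}
\]
is at most $d\,8^{|\Sigma|}\,v_d\,b^{d/2}\prod_p\vol(Y_p)$.
\end{lemma}

\begin{proof}
We use Siegel's formula for the spin group \cite{Kne61,Wei62}; see also \cite{Ver75}. It says that the mean number of such $z$ with $(z,z)=m>0$ is
\[
 \frac d2v_dm^{d/2-1}\prod_p\alpha_p(m).
\]
Here $\alpha_p$ is the density of the image of the self-dual measure on $Y_p$ under $z\mapsto(z,z)$, with respect to the Haar measure giving $\Z_p$ volume one.

For $p\notin\Sigma$, the function $\alpha_p$ is supported on $\Z_p$. Its Fourier transform at $s\in\Q_p$ is a Gauss integral of absolute value $\max(1,|s|_p)^{-d/2}$. Hence $\alpha_p\leq\sum_{i\geq0}p^{i(1-d/2)}$, and the product over these primes is at most $\zeta(d/2-1)<2$.

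For $p\in\Sigma$, let $\beta_p(i)$ be the volume of the set of $z\in Y_p$ whose norm has valuation $i$. Then $\sum_i\beta_p(i)=\vol(Y_p)$. If $m$ has valuation $i$, then $\alpha_p$ is constant on $m\Z_p^{\times2}$, a set of measure at least $p^{-i}/8$. So $\alpha_p(m)\leq8p^i\beta_p(i)$.

At most $b\prod_{p\in\Sigma}p^{-i_p}$ rational numbers $m\in(0,b]$ are integral outside $\Sigma$ and have prescribed valuations $i_p$ at $p\in\Sigma$. Summing over all $(i_p)$ gives the bound.
\end{proof}

Given a frame $j_p$ at every prime, a lattice $M\subset V$ and $b>0$, put
\[
 m(M,b)=v_d\,b^{d/2}\prod_p\vol(\pr_{j_p}M_p),
\]
with volumes computed in the form of $V$. By the product formula, this number does not change when the form and $b$ are multiplied by the same positive rational number.

\begin{proposition}\label{prop:criterion}
Let $\A$ be an arrangement spanned by roots of $\OO^+(L)$, including $r$. Let $M^1,\dots,M^s$ be lattices in $V$ and $a_1,\dots,a_s>0$. Suppose that every line of $\A$ contains a nonzero $x\in M^i$ with $(x,x)\leq a_i$, for some $i$. Let $j_p$ be an admissible frame at each prime $p$. Let $\Sigma$ be a finite set of primes, containing those dividing $2D$, such that $M^i_p=L_p$ and $j_p(S_0)\subset L_p$ for all $p\notin\Sigma$ and all $i$. If
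\begin{equation}\label{eq:criterion}
 d\,8^{|\Sigma|}\sum_{i=1}^sm(M^i,a_i)<1,
\end{equation}
then $r$ is removable in $\A$.
\end{proposition}

\begin{proof}
By Meyer's theorem, $r^\perp$ contains two rational hyperbolic planes. So there is a similitude $j_0:S\to V$ with $j_0(r_0)=r$. The space $K=j_0(S)^\perp$ is positive definite of dimension $d$. Since $j_0(S_0)\subset L_p$ for almost all $p$, we may assume that $j_p=j_0$ for almost all $p$ without changing \eqref{eq:criterion}.

By Witt's theorem, $j_p=g_pj_0$ for an isometry $g_p$ fixing $r$. After multiplying it on the right by an isometry of $K_p$, we may take $g_p$ in $\Spin(r^\perp)(\Q_p)$, with $g_p=1$ for almost all $p$. Let $Y^i\subset K$ be the lattice with completions $Y^i_p=\pr_{j_0}(g_p^{-1}M^i_p)$. Then $Y^i_p$ is isometric to $\pr_{j_p}M^i_p$, and it is unimodular for $p\notin\Sigma$. By Lemma~\ref{lem:mean} and \eqref{eq:criterion}, there is $g'\in\Spin(K)(\mathbb A)$ such that, for every $i$,
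\begin{equation}\label{eq:noshort}
 z\in K,\quad(z,z)\leq a_i,\quad z\in g'_pY^i_p\text{ for all }p\qquad\Longrightarrow\qquad z=0.
\end{equation}

Strong approximation for the indefinite group $\Spin(r^\perp)$ \cite[Theorem 7.12]{PR94} lets us write
\[
 g_pg_p'^{-1}=\kappa_p\gamma\quad\text{for all }p,
\]
where $\gamma\in\Spin(r^\perp)(\Q)$ and $\kappa_p$ preserves $L_p$ and all $M^i_p$. Put $j=\gamma j_0$ and $V'=j(S)$. At each prime, $j=\kappa_p^{-1}j_p$ is admissible.

Suppose that $x\in M^i$ has $(x,x)\leq a_i$ and that its mirror meets $\D_{V'}^\bullet$. The projection of $x$ to $V'$ is orthogonal to a negative plane, so it has non-negative norm. Hence $z=\pr_{j_0}(\gamma^{-1}x)$ has norm at most $a_i$. Also $\gamma^{-1}x=g'_pg_p^{-1}\kappa_px$, so $z\in g'_pY_p^i$ for all $p$. By \eqref{eq:noshort}, $z=0$, that is, $x\in V'$. Thus $V'$ satisfies the hypothesis of Lemma~\ref{lem:formal}(3).

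Now let $y\in S_0$ be primitive, and suppose that $jy$ spans a line of $\A$. By \eqref{eq:admissible} at all primes, $(y,y)=1$ and $y=ar_0+w$ with $w\in8W_0$. Then $a^2\equiv1\pmod{64}$, so $\pm y\in r_0+8S_0$. Therefore $j$ identifies $\A|_{V'}$ with a subarrangement of $\A_0$ containing the line of $r_0$. The result follows from Theorem~\ref{thm:model} and parts (1) and (3) of Lemma~\ref{lem:formal}.
\end{proof}

A frame for a root in a small Jordan block may meet many mirrors of other types. We therefore remove the types one at a time, beginning with the densest.

\begin{theorem}\label{thm:lattices}
Let $L$ be a reduced lattice of signature $(n,2)$ with $n\geq12$. If
\begin{equation}\label{eq:bound}
 2^{63+d}\,d\,v_d\cdot16^{\omega(D)}D^{-1/2}<1,
\end{equation}
then no finite-index subgroup of $\OO^+(L)$ has a reflective cover. This condition fails for only finitely many isometry classes of $L$, and it always holds when $n\geq200$.
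\end{theorem}

\begin{proof}
List the divisors of $D$ in increasing order of
\[
 \Delta(\delta)=\prod_{p\mid D}p^{k-\rho_p(\delta)},
\]
breaking ties arbitrarily. Let $\A_\delta$ be the arrangement of roots of $\OO^+(L)$ whose type is $\delta$ or comes after $\delta$. By parts (1) and (2) of Lemma~\ref{lem:formal}, it suffices to show that every root $r$ of type $\delta$ is removable in $\A_\delta$.

Use the frames of Lemma~\ref{lem:fine} at $p\mid D$, and those of Lemma~\ref{lem:crude} with $\varphi=0$ at all other primes. Let $\delta'$ be a type occurring in $\A_\delta$, and let $I$ be the set of primes dividing exactly one of $\delta,\delta'$. For $p\in I$ we have $\rho_p(\delta')=k-\rho_p(\delta)$. So $\Delta(\delta')\geq\Delta(\delta)$ gives $\prod_{p\in I}p^{\rho_p(\delta)}\geq\prod_{p\in I}p^{k/2}$, and
\[
 \prod_{p\in I}p^{(5-\rho_p(\delta))/2}\leq\prod_{p\in I}p^{(5-k/2)/2}\leq\prod_{p\in I}p^{-1/2}.
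\]
Computing in the form of $M_{\delta'}$, we obtain
\[
 m(M_{\delta'},4\delta')\leq v_d\,2^d\cdot2^{60}D^{-1/2}.
\]
There are at most $2^{\omega(D)}$ types, and we may take $|\Sigma|=\omega(D)+1$. In view of \eqref{eq:type}, the inequality \eqref{eq:bound} implies \eqref{eq:criterion}, and $r$ is removable.

The factor $16^{\omega(D)}D^{-1/2}=\prod_{p\mid D}16p^{-1/2}$ tends to zero as $D\to\infty$. It is largest when $D$ is the product of the odd primes below $256$, and is then less than $2^{46}$. The factor $2^dd\,v_d=2^dd\,\pi^{d/2}/\Gamma(d/2+1)$ tends to zero as $d\to\infty$, and is less than $2^{-140}$ for $d\geq197$. This proves the last two assertions.
\end{proof}

\section{Finiteness of groups with reflective covers}\label{sec:finiteness}

In this section, we treat the subgroups of a fixed group and finish the proofs. Fix a reduced lattice $L$ of rank $k\geq14$.

Let $q$ be a power of a prime $p$. We call a finite-index subgroup $\Gamma\subset\OO^+(L)$ \emph{$q$-confined} if all its roots lie in $\bigcup_{E\in\mathcal E}(E+qL_p)$ for a family $\mathcal E$ of $\Z_p$-module direct summands of $L_p$ of one of two kinds:
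\begin{itemize}
\item $\mathcal E=\{E,E^\perp\}$, with $0<\rk E<k$;
\item $\mathcal E$ consists of at most $k^2$ summands of rank one.
\end{itemize}

\begin{proposition}\label{prop:confined-removable}
There is $q_0=q_0(L)$ such that a $q$-confined group with $q\geq q_0$ has no reflective cover.
\end{proposition}

\begin{proof}
For $E\in\mathcal E$, put $M^E=L\cap(E+qL_p)$. Every root of $\Gamma$ lies in some $M^E$ and has norm at most $4D$. Call $E$ \emph{small} if $\rk E<d$. Since $2d>k$, at most one member $E_1$ of $\mathcal E$ is not small. For small $E$ and any frame $j$ at $p$,
\begin{equation}\label{eq:index}
 [\pr_jL_p:\pr_jM^E_p]\geq q,
\end{equation}
because the quotient is $(\Z/q)^d$ modulo a subgroup with fewer than $d$ generators.

Let $\A$ be the arrangement of all roots of $\Gamma$. Let $\A'$ be spanned by the roots lying in $M^E$ for some small $E$. It is an arrangement, being invariant under the level $q$ subgroup of $\Gamma$.

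Let $r$ be a root outside $\A'$, so that $r\in M^{E_1}$. Choose a surjective linear form $L_p\to\Z_p$ vanishing on $E_1$. Its value at $r$ is divisible by $q$. As $r$ is primitive, we can change it modulo $q$ to a surjective form $\varphi$ with $\varphi(r)=0$ and $\varphi(M_p^{E_1})\subset q\Z_p$. Take the frames of Lemma~\ref{lem:crude}, using $\varphi$ at $p$ and the zero form elsewhere. Then $\varphi$ factors through $\pr_{j_p}$, so \eqref{eq:index} holds for $E_1$ as well. With $\Sigma$ the set of primes dividing $2Dp$, the left side of \eqref{eq:criterion} is at most
\[
 d\,8^{\omega(D)+2}\,k^2\,v_d\,(4D)^{d/2}(2D)^{60}\,q^{-1}.
\]
Choose $q_0$ so that this is less than one for $q\geq q_0$. Then $r$ is removable in $\A$.

For a root in $\A'$, the same estimate, with $\varphi=0$ and only the small $E$, shows that it is removable in $\A'$. Lemma~\ref{lem:formal}(2) completes the proof.
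\end{proof}

It remains to show that almost all subgroups are confined. We need three standard facts on reflection groups. The third is a case of Steinberg's theorem on exterior powers, whose proof we include in order to cover finite fields.

\begin{lemma}\label{lem:reflection}
Let $U$ be a nondegenerate quadratic space of dimension $k\geq14$ over $\Q_p$, or over $\F_p$ with $p$ odd. Let $\mathcal X\subset U$ be a set of anisotropic vectors, and let $R$ be the group generated by their reflections.
\begin{enumerate}
\item If a subspace $E$ is $R$-invariant, then $\mathcal X\subset E\cup E^\perp$.
\item If $R$ is irreducible and finite, of order invertible in the field, then $\mathcal X$ lies in at most $k^2$ lines.
\item If $R$ is irreducible on $U$, then it is irreducible on $\mathfrak{so}(U)\simeq\bigwedge^2U$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), if $x\in\mathcal X$ is not orthogonal to $v\in E$, then $v-\sigma_xv$ is a nonzero multiple of $x$ in $E$.

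If $R$ is irreducible, then $\mathcal X$ spans $U$, and the graph on $\mathcal X$ joining non-orthogonal vectors is connected. In (2) over $\Q_p$, we may view $R$ as a finite subgroup of $\OO_k(\C)$ and conjugate it into $\OO_k(\R)$. It is then an irreducible Coxeter group of type $A_k$, $B_k$ or $D_k$, so it has at most $k^2$ reflections. Over $\F_p$, lift $U$ to a unimodular $\Z_p$-lattice, and lift $R$ to its orthogonal group by the Schur--Zassenhaus theorem. Reflections lift to reflections and the lifted group is irreducible, so the previous case applies.

For (3), write $x\otimes y$ for the endomorphism $v\mapsto(y,v)x$. As a derivation of $\bigwedge^2U$, the rank one map $x\otimes x$ acts by a nonzero multiple of $1-\sigma_x$. An $R$-submodule is therefore stable under the Lie algebra $\mathfrak g$ generated by the $x\otimes x$ with $x\in\mathcal X$. We have
\begin{align*}
 [x\otimes x,\,y\otimes y]&=(x,y)(x\otimes y-y\otimes x),\\
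 [x\otimes x,\,x\otimes y-y\otimes x]&=(x,x)(x\otimes y+y\otimes x)-2(x,y)\,x\otimes x,\\
 [x\otimes y,\,y\otimes z]&=(y,y)\,x\otimes z-(x,z)\,y\otimes y.
\end{align*}
The first two identities put $x\otimes y$ in $\mathfrak g$ for adjacent $x,y$, and the third extends this along paths. So $\mathfrak g=\mathfrak{gl}(U)$, which acts irreducibly on $\bigwedge^2U$.
\end{proof}

The next proof follows the strong approximation arguments of \cite{MVW84,Nor87}. We use two published results. By Nori \cite[Theorem A]{Nor87}, if $p$ is large in terms of $k$, then a subgroup of $\GL_k(\F_p)$ generated by its elements of order $p$ is determined by the linear span of their logarithms. By Kneser \cite{Kne79}, every arithmetic subgroup of $\Spin(V)(\Q)$ is a congruence subgroup, since $V$ has dimension at least $8$ and real Witt index $2$.

\begin{proposition}\label{prop:confined}
Fix $q_0$. Among the finite-index subgroups of $\OO^+(L)$ containing $-1$, all but finitely many are $q$-confined for some $q\geq q_0$.
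\end{proposition}

\begin{proof}
Suppose that distinct groups $\Gamma_1,\Gamma_2,\dots$ are not $q$-confined for any $q\geq q_0$. In particular, each has a root. Since $\OO^+(L)$ is finitely generated, their indices tend to infinity. Let $R_i\subset\Gamma_i$ be generated by the reflections in the roots of $\Gamma_i$. Choose $p_0$ larger than $q_0$, $2D$, $2k$ and Nori's bound.

\emph{Large primes.} Let $p>p_0$. Let $G_p\subset\OO(L/pL)$ be the image of $\Spin(L/pL)$. It is quasisimple, and it is the subgroup generated by all elements of order $p$. Since $\Gamma_i$ is not $p$-confined, parts (1) and (2) of Lemma~\ref{lem:reflection} show that $R_i$ modulo $p$ is irreducible and has an element of order $p$. By part (3), the logarithms of such elements span $\mathfrak{so}(L/pL)$. By Nori's theorem, $R_i$ modulo $p$ contains $G_p$.

\emph{Small primes.} Let $p\leq p_0$. After passing to a subsequence, the set of roots of $\Gamma_i$ modulo $p^\nu$ is eventually constant for each $\nu$. Let $\mathcal X\subset L_p$ be the inverse limit of these sets. By \eqref{eq:type}, its vectors are anisotropic and their reflections preserve $L_p$. Let $R$ be the closed group generated by these reflections.

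If $R$ were reducible on $V_p$, or finite, then Lemma~\ref{lem:reflection} would make $\Gamma_i$ $p^\nu$-confined for any given $\nu$ and all large $i$. So $R$ is an infinite irreducible compact $p$-adic Lie group. By Lemma~\ref{lem:reflection}(3), its Lie algebra is $\mathfrak{so}(V_p)$, and $R$ contains an open normal pro-$p$ subgroup $C$ of $\OO(L_p)$. The Frattini subgroup of $C$ is open, and $R_i$ and $R$ have the same image modulo it for large $i$. Hence the closure of $R_i$ contains $C$ for large $i$.

\emph{The adelic closure.} Let $\KK_p$ be the inverse image of $\OO(L_p)$ in $\Spin(V)(\Q_p)$. Let $\Lambda_i$ be the inverse image of $\Gamma_i$ in $\Spin(V)(\Q)$, and let $H_i$ be its closure in $\KK=\prod_p\KK_p$. The determinant and the spinor norm map $\OO^+(L)$ to a finite abelian group. So the image of $\Lambda_i$ has bounded index in $\Gamma_i$ and contains $[\Gamma_i,\Gamma_i]$. It follows that $H_i$ maps onto $G_p$ for $p>p_0$, and that its projection to $\KK_p$ has bounded index for $p\leq p_0$.

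We claim that $H_i\supset\KK_p$ for $p>p_0$. Let $\Pi$ be a Sylow pro-$p$ subgroup of $H_i$. For a prime $p'\neq p$, its image in $\KK_{p'}$ is a finite $p$-group that embeds in $\GL_k(\Q_{p'})$, and so is abelian because $p>k$. Thus $[\Pi,\Pi]\subset N:=H_i\cap\KK_p$. The Sylow $p$-subgroups of $G_p$ are not abelian. Hence the image of $N$ is a normal subgroup of $G_p$ of order divisible by $p$, and equals $G_p$.

Take an element of $N$ that acts on $L_p$ as $1+A$ and has order $p$ modulo $p$. Since $A^k\equiv0\pmod p$ and $p>2k$,
\[
 (1+A)^p\equiv1+pA\,(1+A\,Q(A))\not\equiv1\pmod{p^2}
\]
for an integral polynomial $Q$. So $N$ has nonzero image in the first congruence layer $\mathfrak{so}(L/pL)$ of $\KK_p$. As $N$ is normalized by $R_i$, this image is the whole layer by Lemma~\ref{lem:reflection}(3). Taking $p$-th powers gives all deeper layers. Thus $N$ contains the kernel of $\KK_p\to\Spin(L/pL)$ and has index at most two. Since $\Spin(L/pL)$ is perfect, the claim follows.

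Consequently, $H_i$ is the product of $\prod_{p>p_0}\KK_p$ and a closed subgroup of $\prod_{p\leq p_0}\KK_p$ whose projections have bounded index. Each $\KK_p$ is virtually pro-$p$, and a closed subgroup of a product of pro-$p$ groups for distinct primes is the product of its projections. So $[\KK:H_i]$ is bounded. By Kneser's theorem, $\Lambda_i=H_i\cap\Spin(V)(\Q)$. The indices of the $\Gamma_i$ are therefore bounded, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
The groups $\Gamma$ and $\langle\Gamma,-1\rangle$ have the same roots, so one has a reflective cover if and only if the other does. The latter group has finitely many subgroups of index at most two. We may therefore assume $-1\in\Gamma$.

By Lemma~\ref{lem:reduced}, $\Gamma\subset\OO^+(L)$ for a reduced lattice $L$. If $\Gamma$ has a reflective cover, Theorem~\ref{thm:lattices} shows that $n<200$ and that $L$ belongs to a finite set of isometry classes. For each of these lattices, Propositions~\ref{prop:confined-removable} and~\ref{prop:confined} leave finitely many possibilities for $\Gamma$.
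\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:groups}]
Suppose that $\Gamma$ has no reflective cover. The group $\overline B_\Gamma$ is a quotient of $B_\Gamma$, and the kernels of $B_\Gamma\to\widetilde\Gamma$ and $\overline B_\Gamma\to\Gamma$ are generated by meridians. These die in every finite quotient, which gives (1).

By the Baily--Borel theorem, a finite-index subgroup of $B_\Gamma$ is the fundamental group of a smooth quasi-projective variety. So $B_\Gamma$ is finitely generated. Finitely generated linear groups are residually finite by Malcev's theorem, so the meridians die in every linear representation. This gives (2).

For (3), let $x$ be a root and let $v\in V$ have negative norm. The function $(Z,x)/(Z,v)$ has no zeros or poles on $\Omega_\Gamma/\C^\times$ and winds once along a meridian of $x$. Hence this meridian is nontrivial in both groups.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:forms}]
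Suppose that $\Gamma$ has no reflective cover. Arithmetic groups in these dimensions have finite abelianization, so $F$ is invariant under a finite-index subgroup $\Gamma'\subset\Gamma$. By hypothesis, the local meromorphic $\ell$-th roots of $F$ form an unramified cover of $\Omega_\Gamma$ of degree $\ell$, on which $\Gamma'$ acts. A meridian of a mirror along which $F$ has order $m$ multiplies each $\ell$-th root by $e^{\pm2\pi im/\ell}$. Since the mirror is removable, $\ell\mid m$.

If $F$ is reflective, we apply this for all $\ell$ to a power of $F$ of integral weight. It follows that $F$ has neither zeros nor poles. By the Koecher principle it is constant, a contradiction.
\end{proof}

\smallskip
\noindent
\textbf{Disclosure of AI use.} This paper was produced by an AI system. Its arguments have not been independently refereed.

\end{document}
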